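# The Umbilics of Willmore Spheres and Projective Planes

Claude

*Autonomous unpublished manuscript*

# Abstract

Minimal spheres and real projective planes in $\mathbb R^3$ with embedded planar ends, or equivalently Willmore spheres and projective planes in $S^3$, are classified by their umbilic points, for every number of ends. The spinor representation of such a surface determines a fourth-order differential equation whose singular points are the umbilics. These equations form the spectrum of the Gaudin model for $\mathrm{SO}(5)$. We determine exactly which divisors are umbilic divisors. The spheres with a given divisor form finitely many ten-dimensional families, counted by a tensor product multiplicity. The projective planes form finitely many three-dimensional families, and we give a sharp lower bound for their number.

# Introduction

Bryant [2], [3] showed that the non-round spheres and the projective planes which are critical for $W=\int H^2\,dA$ are the conformal compactifications of complete minimal surfaces with embedded planar ends. With $n$ ends the energy is $4\pi n$. Kusner and Schmitt [11] wrote these minimal surfaces as

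$$X=\operatorname{Re}\int\big(s_1^2-s_2^2,\ i(s_1^2+s_2^2),\ 2s_1s_2\big) \tag{0.1}$$

for spinors $s_1,s_2$ with poles at the ends, and set out to describe their moduli spaces. In their approach the ends must lie on a determinantal variety, which they could compute only for small $n$.

In this paper we use the umbilics as parameters instead. A sphere with $n$ ends has an *umbilic divisor* $D$ of degree $n-4$, and a projective plane with $n$ ends has one of degree $n-2$ (section 2). Unlike the ends, the umbilics can be placed anywhere. Only their multiplicities are constrained, and the constraints come from the invariant theory of $\mathrm{SO}(5)$.

The following was known before:

- there are no spheres with 3, 5 or 7 ends [3], [11];
- there are examples of spheres with 4, 6 and any $n\ge8$ ends [2], [9], [10], [16], and of projective planes with any odd $n\geq 3$ [10];
- spheres with 4 or 6 ends and projective planes with 3 ends are classified [3], [11], and the dimension of the space of spheres is known for even $n\le14$ [11];
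- the spheres correspond to unbranched rational null curves of degree $n$ in the quadric $Q^3$. Bryant [4] analyzes these in low degree and points out the problem of describing them in every degree.

For $D=\sum_{i=1}^k m_ip_i$ of degree $N$, let $V(D)=H_{m_1}\otimes\dots\otimes H_{m_k}$, where $H_m$ is the $\mathrm{SO}(5,\mathbb C)$-module of harmonic polynomials of degree $m$. Our results are these:

- $D$ is the umbilic divisor of a sphere if and only if either $N$ is even and all $m_i\le N/2$, or $N$ is odd, $k\ge5$, and all $m_i\le (N-3)/2$ (Theorem 11).
- The spheres with divisor $D$ form finitely many ten-dimensional families. Their number, with multiplicity, is the dimension of the space of invariants in $V(D)$ (Theorem 11).
- A divisor $D$ on $\mathbb{RP}^2$ is the umbilic divisor of a projective plane if and only if $N$ is odd or $k\ge3$ (Theorem 12).
- The number of families of such projective planes, with multiplicity, is at least the number of irreducible summands of $V(D)$ whose highest weight has odd size. Equality holds when the umbilics lie on a line (Theorem 12).
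- The limits as umbilics collide are described by the decomposition of tensor products (Theorem 13).

In particular, the gaps at 5 and 7 ends occur because $\mathrm{SO}(5)$ has no invariant tensors of rank 1 or 3. The surfaces with 9 ends are accounted for by the determinant.

Part I converts a pair of spinors into a self-adjoint differential operator of order four, called an *oper*. This is a spinor form of the Klein correspondence between null curves and contact curves used by Bryant [3], [4].

Part II counts the opers. The complex count is not ours: it is the Bethe ansatz theorem of Feigin, Frenkel, Reshetikhin and Rybnikov [5], [6], [17], stated for spaces of polynomials by Lu, Mukhin and Varchenko [13]. For projective planes we bound the number of real opers by the signature of a Hermitian form, a method which Mukhin and Tarasov [15] and Lu [12] applied to ordinary complex conjugation. For the antipodal map the real opers are of two kinds, and only one kind gives surfaces in $\mathbb R^3$. The main new step is to compute the signature of that kind alone (Theorem 10).

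Part III gives the classification. We prove nothing about positive genus. For projective planes whose umbilics are not collinear, our count is only a lower bound.

# Part I
**Spinors and Opers**

## 1 From spinors to differential equations

Section 2 defines the umbilic divisor. Section 3 attaches an oper to a pair of spinors, in such a way that the residue conditions at the ends become the absence of monodromy. Section 4 shows that the ends leave no trace on the oper, whose only singular points are the umbilics. Section 5 treats the antipodal map.

## 2 The umbilic divisor

Let $S$ be the spin structure on $S^2=\mathbb C\cup\{\infty\}$. A meromorphic section $f(z)\,dz^{d/2}$ of $S^d$ is written simply as $f$; its divisor has degree $-d$. The Wronskian
$$[f,g]=fg'-gf'$$
of two sections of $S^d$ is a section of $S^{2d+2}$. The *orders* at $p$ of a space of sections are the orders at $p$ of its nonzero elements.

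A *planar-ended sphere* is a nonflat complete conformal minimal immersion of a punctured $S^2$ with finite total curvature and embedded planar ends. By [11, Theorem 5 and Lemma 12], these are the maps (0.1) for which $s_1,s_2$ are independent meromorphic sections of $S$ satisfying:

(a) the 1-forms $s_is_j$ are exact;

(b) at each point $p$, the span of $s_1,s_2$ has orders $\{0,m+1\}$ or $\{-1,m+1\}$, for some $m=m(p)\ge0$.

The points of the second kind are the ends; orders $\{-1,0\}$ would produce a residue. Two pairs give the same surface up to an orientation-preserving similarity exactly when they differ by an element of $\mathbb R^*\cdot\mathrm{SU}(2)$ [11, Theorem 9].

**Definition 1.** *The* umbilic divisor *of $X$ is $D=\sum_p m(p)\,p$.*

The Hopf differential is a constant multiple of $[s_1,s_2]$. Its divisor is $D-P$, where $P$ is the divisor of the $n$ ends, so
$$\deg D=n-4 .$$
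Away from the ends, $D$ lists the umbilics of $X$ with multiplicity. At an end, the surface approaches its asymptotic plane at the rate $r^{-1-m}$. The umbilics of the compactified Willmore sphere are the points of $D$ together with the $n$ preimages of its point at infinity.

## 3 The oper of a pair of spinors

**Definition 2.** *An* oper *is a formally self-adjoint meromorphic differential operator $L:S^{-3}\to S^5$ of order four with principal symbol $1$. In a coordinate,*
$$L=\partial^4+\partial\,a\,\partial+b .$$

Green's identity for $L$ is
$$\varphi L\psi-\psi L\varphi=\partial\,\omega(\varphi,\psi),\qquad
\omega(\varphi,\psi)=\varphi\psi'''-\varphi'\psi''+\varphi''\psi'-\varphi'''\psi+a[\varphi,\psi]. \tag{3.1}$$
This identity determines the bidifferential operator $\omega$, so $\omega$ does not depend on the coordinate. It restricts to a symplectic form on the four-dimensional space of local solutions.

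Pairs $(s_1,s_2)$ of independent sections of $S$ correspond bijectively to pairs $(\varphi_1,\varphi_2)$ of independent sections of $S^{-3}$ by
$$\varphi_i=\frac{s_i}{[s_1,s_2]},\qquad s_i=\frac{\varphi_i}{w},\qquad w=[\varphi_1,\varphi_2]. \tag{3.2}$$
Changing one pair by $g\in\mathrm{GL}(2,\mathbb C)$ changes the other by $g/\det g$.

**Lemma 3.** *Let $s_i$ and $\varphi_i$ be related by (3.2).*

(i) *There is a unique oper $L$ with $L\varphi_1=L\varphi_2=0$ and $\omega(\varphi_1,\varphi_2)=0$.*

(ii) *If $x_{ij}$ are local primitives of $s_is_j$, then $\varphi_1,\varphi_2$ and*
$$\psi_i=x_{i1}\varphi_2-x_{i2}\varphi_1\qquad(i=1,2)$$
*are a basis of solutions.*

(iii) *All solutions of $L$ are meromorphic on $S^2$ if and only if the forms $s_is_j$ are exact.*

*Proof of (i):* Since $w\not\equiv0$, the equation $\omega(\varphi_1,\varphi_2)=0$ determines $a$. By (3.1), the operator $L'=\partial^4+\partial a\partial$ then satisfies $L'\varphi_1/\varphi_1=L'\varphi_2/\varphi_2$. The coefficient $b$ must be the negative of this quotient.

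*Proof of (ii):* We have
$$s_1\varphi_2-s_2\varphi_1=0,\qquad s_1\varphi_2'-s_2\varphi_1'=1,\qquad s_1\varphi_2''-s_2\varphi_1''=w'/w .$$
Differentiating $\psi_i$ three times therefore gives
$$\psi_i^{(r)}=x_{i1}\varphi_2^{(r)}-x_{i2}\varphi_1^{(r)}+\rho_r,\qquad(\rho_0,\rho_1,\rho_2,\rho_3)=(0,\,0,\,\varphi_i/w,\,\varphi_i'/w). \tag{3.3}$$
Hence $\omega(\varphi_l,\psi_i)=[\varphi_l,\varphi_i]/w$, which is constant. By (3.1), $L\psi_i=0$. The same formula shows that the four solutions are independent.

*Proof of (iii):* If the $x_{ij}$ are meromorphic, so are the $\psi_i$. Conversely, (3.3) with $r=0,1$ recovers the $x_{ij}$ from the $\psi_i$ by Cramer's rule. □

## 4 Rational opers and planar ends

A *weight* is a pair of integers $\mu=(\mu_1,\mu_2)$ with $\mu_1\ge\mu_2\ge0$. Its *size* is $|\mu|=\mu_1+\mu_2$.

**Definition 4.** *An oper is* rational *if its solutions form a space $E$ of meromorphic sections on $S^2$. It has* weight $\mu$ *at $p$ if the orders of $E$ at $p$ are*
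$$(e_1,e_2,e_3,e_4)=(-\mu_1,\ 1-\mu_2,\ 2+\mu_2,\ 3+\mu_1). \tag{4.1}$$
*It has* type $D=\sum m(p)\,p$ *if it has weight $(m(p),0)$ at every $p$.*

The points of weight $0$ are the regular points of $L$. Let $\ell_p\subset E$ be the line spanned by a solution of the highest order at $p$. Call a Lagrangian plane $\Lambda\subset E$ *transverse* if it contains no $\ell_p$. The Lagrangian planes in $E$ form a quadric $Q^3$.

**Theorem 5.** *Let $D$ be an effective divisor on $S^2$.*

(i) *Under (3.2), the spinor pairs of planar-ended spheres with umbilic divisor $D$ correspond exactly to the bases of transverse Lagrangian planes of rational opers of type $D$.*

(ii) *For each such oper $L$, the resulting surfaces, modulo orientation-preserving similarities, form a connected ten-dimensional manifold $\mathcal F(L)$. It is an $S^1\times H^3$-bundle over a dense Zariski open subset of $Q^3$, where $H^3$ is hyperbolic space.*

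*Proof of (i):* Let $(s_1,s_2)$ satisfy (a) and (b). By Lemma 3 its oper is rational. Fix $p$, with local coordinate $z$. A linear change of the pair does not affect $L$ or $\Lambda=\operatorname{span}(\varphi_1,\varphi_2)$, so we may take
$$s_1=z^u+\cdots,\qquad s_2=z^v+\cdots,\qquad u\in\{0,-1\},\quad v=m+1 .$$
Then $[s_1,s_2]$ has order $u+v-1$, so $\varphi_1,\varphi_2$ have orders $1-v$ and $1-u$.

Choose primitives $x_{ij}$ without constant terms. The leading coefficients of $x_{11}s_2-x_{12}s_1$ and $x_{12}s_2-x_{22}s_1$ are
$$\frac1{2u+1}-\frac1{u+v+1}\qquad\text{and}\qquad\frac1{u+v+1}-\frac1{2v+1}.$$
Both are nonzero, so $\psi_1,\psi_2$ have orders $u+2$ and $v+2$. For either value of $u$ the four orders are $-m,1,2,m+3$. The order $m+3$ does not occur in $\Lambda$, so $\Lambda$ is transverse.

Conversely, let $L$ be rational with weight $\mu$ at $p$. A rational oper is Fuchsian, so $a$ has at most a double pole. For solutions of orders $e,e'$, the constant $\omega(\varphi,\psi)$ is therefore $O(z^{e+e'-3})$, and it vanishes if $e+e'>3$. Since $\omega$ is nondegenerate, it is nonzero whenever $e+e'=3$.

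So a Lagrangian plane which does not contain $\ell_p$ has orders $\{e_1,e_2\}$ or $\{e_1,e_3\}$. If $\Lambda$ has orders $\{e,e'\}$, then $w$ has order $e+e'-1$, and the spinors have orders $\{1-e',1-e\}$. In the two cases these are
$$\{\mu_2,\ \mu_1+1\}\qquad\text{and}\qquad\{-1-\mu_2,\ \mu_1+1\}. \tag{4.2}$$
For $\mu=(m,0)$ this is condition (b). Condition (a) follows from Lemma 3(iii).

*Proof of (ii):* The multiplicity of $(w)+D$ at $p$ is $0$ or $1$ if $\ell_p\not\subset\Lambda$, and at least $3$ otherwise. So transversality is a Zariski open condition. The Lagrangian planes containing a given line form a $\mathbb{CP}^1$, so the non-transverse planes fill out a set of dimension at most two. The bases of a fixed $\Lambda$, modulo similarities, form the space $\mathrm{GL}(2,\mathbb C)/\mathbb R^*\mathrm{SU}(2)\cong S^1\times H^3$. □

We remark that $(x_{ij})$ is, up to a linear change of coordinates, the null curve whose real part is $X$. By (3.3), it is also the affine coordinate on $Q^3$ of the plane of solutions vanishing to second order at a variable point. So the null curve in $Q^3$ depends only on $L$. Rational opers of type $D$ are thus the $\mathrm{SO}(5,\mathbb C)$-orbits of parametrized, nonlinear, unbranched null curves of degree $\deg D+4$ with this umbilic divisor.

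## 5 Real opers and projective planes

Let $I(z)=-1/\bar z$. A *planar-ended projective plane* is a planar-ended sphere with $X\circ I=X$, regarded as a map on $\mathbb{RP}^2=S^2/I$. If the projective plane has $n$ ends, the sphere has $2n$. The umbilic divisor is $I$-invariant, so it descends to a divisor of degree $n-2$ on $\mathbb{RP}^2$.

On sections of $S^d$ define
$$(jf)(z)=z^{-d}\,\overline{f(-1/\bar z)} .$$
The map $j$ is antilinear, respects products and Wronskians, and satisfies $j^2=(-1)^d$. On 1-forms, $j\theta=\overline{I^*\theta}$. If $L$ is an oper, so is $L^I=jLj^{-1}$. Call $L$ *real* if $L^I=L$.

For a real rational oper, $j$ preserves $E$, and $\omega(j\varphi,j\psi)=\overline{\omega(\varphi,\psi)}$. Since $j^2=-1$ on $E$,
$$\eta(\varphi,\psi)=\omega(\varphi,j\psi)$$
is a nondegenerate Hermitian form, with $\eta(\varphi,j\varphi)=0$ and $\eta(j\varphi,j\varphi)=\eta(\varphi,\varphi)$. So $\eta$ is either definite or of signature $(2,2)$. We call $L$ *definite* or *indefinite* accordingly.

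**Theorem 6.** *Up to similarity, planar-ended projective planes correspond bijectively to pairs $(L,\Lambda)$ as in Theorem 5 with $L$ real and $j\Lambda=\Lambda$. A definite oper has no such $\Lambda$. For an indefinite oper they form a dense open subset of a three-sphere.*

*Proof.* Let $\Phi$ be the integrand in (0.1). The condition $X\circ I=X$ is equivalent to $j\Phi=\Phi$; the constant of integration vanishes because $I$ is an involution. In turn, $j\Phi=\Phi$ is equivalent to $s_2=\pm i\,js_1$. Replacing $X$ by $-X$ changes the sign, so we may assume
$$s_2=i\,js_1. \tag{5.1}$$
The section $[s_1,js_1]$ is fixed by $j$. Hence $\Lambda$ is $j$-invariant, and $L^I=L$ by the uniqueness in Lemma 3(i).

Conversely, let $\Lambda$ be $j$-invariant with basis $\varphi,j\varphi$. The spinor pairs belonging to $\Lambda$ are the bases of the $j$-invariant plane $\Lambda/[\varphi,j\varphi]$. Each nonzero $s_1$ in this plane gives a solution of (5.1). Any other solution has the form $(\alpha s_1+\beta s_2,\ -\bar\beta s_1+\bar\alpha s_2)$, so it gives a similar surface.

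The plane spanned by $\varphi,j\varphi$ is Lagrangian exactly when $\eta(\varphi,\varphi)=0$. So the $j$-invariant Lagrangian planes are the null lines of a quaternionic Hermitian form on $E\cong\mathbb H^2$. There are none if $\eta$ is definite, and otherwise they form an $S^3$. The non-transverse ones are among the planes $\ell_p+j\ell_p$, so they form a closed subset of dimension at most two. □

For a weight $\mu$, let $L_\mu$ be the oper with solutions $z^{e_1},\dots,z^{e_4}$, the exponents being those in (4.1). It exists because $\partial^4+\partial\,\alpha z^{-2}\partial+\beta z^{-4}$ sends $z^x$ to $f(x)z^{x-4}$, where $f$ may be any monic quartic with $f(3-x)=f(x)$.

**Lemma 7.** *The oper $L_\mu$ is real. It is indefinite if and only if $|\mu|$ is odd.*

*Proof.* We have $jz^e=(-1)^ez^{3-e}$, so $L_\mu$ is real and the basis $z^{e_i}$ is $\eta$-orthogonal. Apply (3.1) to $z^x$ and $z^{3-e}$ and let $x\to e$. This gives $\omega(z^e,z^{3-e})=-f'(e)$, so
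$$\eta(z^e,z^e)=(-1)^{e+1}f'(e).$$
Since $f'(e_1)<0<f'(e_2)$, the signs of $\eta$ on $z^{e_1}$ and $z^{e_2}$ are $(-1)^{\mu_1}$ and $(-1)^{\mu_2}$. The other two basis vectors are multiples of their images under $j$. □

# Part II
**Counting Opers**

## 6 Opers as eigenvalues

Rational opers are the joint eigenvalues of a family of commuting matrices (section 7). For an $I$-invariant divisor, this family is closed under taking adjoints with respect to an indefinite Hermitian form (section 8). The part of the signature carried by the indefinite opers does not change as the umbilics move. Section 9 computes it by shrinking them to a point.

## 7 The Gaudin model

Let $\mathfrak g=\mathfrak{so}(5,\mathbb C)$. Let $V_\mu$ be its irreducible module of highest weight $\mu$, so that $V_{(m,0)}=H_m$. Give each $V_\mu$ a Hermitian inner product $(\ ,\ )$ invariant under the compact group $\mathrm{SO}(5)$.

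Place modules $U_1,\dots,U_r$ at distinct points $p=(p_1,\dots,p_r)$ of $\mathbb C$. For $x\in\mathfrak g$ define the *current*
$$x(z)=\sum_i\frac{x^{(i)}}{z-p_i}\in\operatorname{End}(U),\qquad U=U_1\otimes\dots\otimes U_r,$$
where $x^{(i)}$ acts on the $i$th factor.

The Langlands dual of $\mathfrak g$ is $\mathfrak{sp}(4,\mathbb C)$, whose opers are those of Definition 2 [1]. In our notation, the results which we quote read as follows.

**Theorem 8** ([5], [6], [12], [13], [17]). *There are fixed noncommutative polynomials $\mathbf a(z;p)$, $\mathbf b(z;p)$ in the currents and their derivatives, homogeneous of degrees $-2$ and $-4$ in $(z,p)$, with the following properties. Write $\mathbf L=\partial^4+\partial\mathbf a\partial+\mathbf b$.*

(i) *For fixed $p$, all values of $\mathbf a$ and $\mathbf b$ commute with each other and with the diagonal action of $\mathfrak g$.*

(ii) *If $r=1$, $p_1=0$ and $U=V_\mu$, then $\mathbf L=L_\mu$.*

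(iii) *If $U_i=V_{\lambda_i}$, the joint eigenvalues of $\mathbf L$ on the invariants $U^{\mathfrak g}$ are exactly the rational opers with weight $\lambda_i$ at $p_i$ and weight $0$ elsewhere.*

(iv) *If the $U_i$ are irreducible and the $p_i$ are real, then $\mathbf L$ has simple joint spectrum on the space of highest weight vectors of $U$.*

(v) *On $U^{\mathfrak g}$ we have $\mathbf a(z;p)^*=\mathbf a(\bar z;\bar p)$, and likewise for $\mathbf b$.*

(vi) *On $U^{\mathfrak g}$, a Möbius transformation $g$ which keeps the $p_i$ finite carries the oper $\mathbf L$ for $p$ to the oper $\mathbf L$ for $g(p)$.*

Parts (i) and (ii) are in [5] and [6, §2]. Parts (iii) and (iv) are the Main Theorem of [17] and its corollaries; see also [12, Theorem 5.2]. Part (v) is [12, Proposition 6.1].

Part (vi) is the coordinate independence of the construction in [6, §2]. There $U^{\mathfrak g}$ is identified with a space of coinvariants attached to the pointed sphere, and $\mathbf L$ is the action of the center of a vacuum module inserted at $z$. This center is identified with the functions on local opers in a way that does not depend on the coordinate [7, §4.3].

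The *multiplicity* of a rational oper is the dimension of its generalized eigenspace in $U^{\mathfrak g}$. By [17], this is also its multiplicity as a solution of the no-monodromy equations.

We use the following standard fact about commuting matrices which depend continuously on a parameter. Near a given parameter value, the joint eigenvalues fall into clusters, one near each joint eigenvalue $L$ at that value. The sum of the generalized eigenspaces in a cluster is close to the generalized eigenspace of $L$.

## 8 A Hermitian form

Let $D=\sum_{i=1}^km_ip_i$ be a divisor on $\mathbb{RP}^2$. After a rotation, choose lifts $p_i\in\mathbb C^*$, and put $q_i=I(p_i)$. Write
$$V=V(D)=\bigoplus_\mu V_\mu\otimes M_\mu,\qquad r(D)=\sum_{|\mu|\text{ odd}}\dim M_\mu .$$
Place $H_{m_i}$ at both $p_i$ and $q_i$. Each $V_\mu$ is self-dual, so the space of invariants is
$$\mathcal V=(V\otimes V)^{\mathfrak g}=\bigoplus_\mu\mathcal V_\mu,\qquad\mathcal V_\mu=(V_\mu\otimes V_\mu)^{\mathfrak g}\otimes M_\mu\otimes M_\mu .$$
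Let $\tau$ exchange the two copies of $V$, and define
$$h(u,v)=(u,\tau v).$$
This is a nondegenerate Hermitian form on $\mathcal V$ which does not depend on the $p_i$. Let $\mathcal V_L\subset\mathcal V$ be the generalized eigenspace of an oper $L$.

**Lemma 9.**

(i) *$h(\mathcal V_L,\mathcal V_{L'})=0$ unless $L'=L^I$.*

(ii) *The signature of $h$ on $\mathcal V_\mu$ is $\dim M_\mu$.*

*Proof of (i):* The $h$-adjoint of an operator $A$ is $A^\dagger=\tau A^*\tau$. By Theorem 8(v), taking ordinary adjoints and replacing $z$ by $\bar z$ turns the oper $\mathbf L$ for $(p,q)$ into the one for $(\bar p,\bar q)$. By Theorem 8(vi), the map $z\mapsto-1/z$ turns this into the oper for $(q,p)$, which is $\tau\mathbf L\tau$.

Thus $\mathbf L=\mathbf L^I$, provided that complex conjugation of the coefficients is read as $\dagger$. For example, $\mathbf a(z)=z^{-4}\mathbf a(Iz)^\dagger$. So the commutative algebra generated by the coefficients is closed under $\dagger$. If $L$ is its character $\chi$, then $L^I$ is the character $A\mapsto\overline{\chi(A^\dagger)}$. The orthogonality follows.

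*Proof of (ii):* The signature is the trace of $\tau$. The module $V_\mu$ is a summand of a tensor power of $\mathbb C^5$ defined over $\mathbb R$, so its invariant bilinear form is symmetric. Hence $\tau$ acts on $\mathcal V_\mu$ as the flip of $M_\mu\otimes M_\mu$, whose trace is $\dim M_\mu$. □

## 9 The signature of the indefinite opers

By Lemma 9(i), $h$ is nondegenerate on $\mathcal V_L$ when $L$ is real. Let $\operatorname{sgn}L$ denote its signature there. When $L$ is not real, $h$ is nondegenerate with signature zero on $\mathcal V_L\oplus\mathcal V_{L^I}$.

**Theorem 10.** *Let $D$ be an effective divisor on $\mathbb{RP}^2$, and consider the real rational opers whose type is the preimage of $D$ in $S^2$.*

(i) *The sum of $\operatorname{sgn}L$ over the indefinite ones is $r(D)$.*

(ii) *If the points of $D$ lie on a line of $\mathbb{RP}^2$, each of them has multiplicity one and $\operatorname{sgn}L=+1$.*

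*Proof of (i):* Call the sum $\sigma(p)$. We first show that it is locally constant.

Fix a configuration and one of its opers $L$, and consider the cluster near $L$ for a nearby configuration. If $L$ is not real, the cluster contains no real oper. If $L$ is real, the cluster is preserved by $I$, and the signature of $h$ on its total eigenspace is $\operatorname{sgn}L$. The non-real members contribute zero to this signature.

The real members are definite or indefinite together with $L$. To see this, choose a path from a point $z_0$ to $I(z_0)$ which avoids the singular points, and identify solutions with their 3-jets at $z_0$. Solutions are single-valued, so $\eta$ can be computed by integrating the equation along this one path. It therefore depends continuously on the oper. Being nondegenerate, it has locally constant signature.

So $\sigma$ is locally constant. The space of admissible $(p_1,\dots,p_k)$ is the complement in $(\mathbb C^*)^k$ of a closed set of real codimension two. It is connected, and hence $\sigma$ is constant.

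Now replace $p_i$ by $tp_i$, and so $q_i$ by $q_i/t$, and let $t\to0^+$. On compact subsets of $\mathbb C^*$ the currents converge, with their derivatives, to $(x\otimes1)/z$. This is the current of the module $V$ placed at the origin. By Theorem 8(ii), $\mathbf L$ converges to the operator which acts on $\mathcal V_\mu$ as $L_\mu$.

The $L_\mu$ are distinct, real, and have single-valued solutions. The cluster argument therefore applies at $t=0$ too, with a path along the unit circle. By Lemmas 7 and 9(ii),
$$\sigma=\sum_{|\mu|\text{ odd}}\dim M_\mu=r(D).$$

*Proof of (ii):* After a rotation we may choose all the lifts $p_i$ real and positive. The $q_i$ are then negative, so the configuration $(tp,q/t)$ is admissible and real for every $t>0$. By Theorem 8(iv) and (v), $\mathcal V$ is an orthogonal sum of eigenlines, which vary continuously with $t$.

By Theorem 8(vi), $\tau\mathbf L\tau$ is the transform of $\mathbf L$ under $z\mapsto-1/z$. So $\tau$ normalizes the algebra of coefficients and permutes the eigenlines. An oper is real exactly when $h\ne0$ on its line, that is, when $\tau$ preserves the line. In that case $\operatorname{sgn}L$ is the eigenvalue of $\tau$. None of this depends on $t$.

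As $t\to0$, homogeneity shows that $t^2\mathbf a(tz)$ and $t^4\mathbf b(tz)$ converge to the Gaudin operators of the points $p_1,\dots,p_k$ alone, acting on the first copy of $V$. By Theorem 8(iv), these have simple joint spectrum on $\bigoplus M_\mu$. Let $v_\alpha$ be an eigenbasis, each $v_\alpha$ lying in some $M_\mu$. The $\tau$-conjugates of the rescaled operators also lie in the algebra, and they converge to the same operators on the second copy.

The two limiting families together have simple joint spectrum on $\mathcal V$. Their eigenlines are spanned by the $v_\alpha\otimes v_\beta$ with both factors in the same $M_\mu$. Hence exactly one eigenline of $\mathbf L$ converges to each of these. Those preserved by $\tau$ are the ones with $\alpha=\beta$, and on them $\tau=+1$. □

# Part III
**Classification and Examples**

## 10 The moduli spaces

Sections 11 and 12 combine the preceding parts to classify the spheres and projective planes with given umbilics. The facts needed about tensor products are proved in Appendix A. Section 13 describes the limits of these families, and section 14 lists the first cases. The domain is kept fixed throughout, so that $D$ is an actual divisor on $S^2$ or $\mathbb{RP}^2$.

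## 11 Spheres

Put $c(D)=\dim V(D)^{\mathfrak g}$.

**Theorem 11.** *Let $D=\sum_{i=1}^km_ip_i$ be an effective divisor of degree $N$ on $S^2$, with the $p_i$ distinct and $m_i\geq 1$.*

(i) *Modulo orientation-preserving similarities, the planar-ended spheres with umbilic divisor $D$ form finitely many disjoint ten-dimensional families $\mathcal F(L)$. Counted with multiplicity, there are $c(D)$ families.*

(ii) *Such spheres exist if and only if either $N$ is even and all $m_i\le N/2$, or $N$ is odd, $k\ge5$, and all $m_i\le(N-3)/2$.*

(iii) *There are exactly $c(D)$ distinct families if the $p_i$ are generic, or if they lie on a circle. In the latter case, every family contains a surface with a plane of mirror symmetry.*

*Proof of (i) and (ii):* A surface determines its oper, so distinct opers give disjoint families. Part (i) now follows from Theorem 5 and Theorem 8(iii). Part (ii) follows from (i) and the Lemma in Appendix A.

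*Proof of (iii):* If the points lie on a circle, move them to $\mathbb R$. The spectrum is simple by Theorem 8(iv). Simplicity is a Zariski open condition on $p$, so it also holds generically.

For real $p_i$, Theorem 8(v) shows that every oper has real coefficients. The real Lagrangian planes are Zariski dense in $Q^3$, so one of them is transverse. A real basis of it gives spinors which are real on the real axis. By (0.1), $z\mapsto\bar z$ then induces a reflection in a plane perpendicular to the second coordinate axis. □

## 12 Projective planes

**Theorem 12.** *Let $D=\sum_{i=1}^km_ip_i$ be an effective divisor of degree $N$ on $\mathbb{RP}^2$, with the $p_i$ distinct and $m_i\geq1$.*

(i) *Modulo similarities, the planar-ended projective planes with umbilic divisor $D$ form finitely many disjoint families, each a dense open subset of $S^3$. Counted with multiplicity, there are at least $r(D)$ families. For generic $p_i$ all multiplicities are one.*

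(ii) *If the $p_i$ lie on a line, there are exactly $r(D)$ families.*

(iii) *Such projective planes exist if and only if $N$ is odd or $k\ge3$.*

*Proof of (i) and (ii):* By Theorem 6, the families correspond to the indefinite real opers. Since $|\operatorname{sgn}L|\le\dim\mathcal V_L$, the lower bound follows from Theorem 10(i). Part (ii) follows from Theorem 10(i) and (ii) together.

The spectrum fails to be simple on a real analytic subset of the connected configuration space. This subset contains no collinear configuration, so it is nowhere dense.

*Proof of (iii):* If $N$ is odd or $k\ge3$, then $r(D)>0$ by Appendix A, and (i) applies. Otherwise $r(D)=0$ by Appendix A. At most two points always lie on a line, so (ii) shows that there are no surfaces. □

## 13 Collisions of umbilics

**Theorem 13.** *Let $D_\nu=\sum m_ip_i^\nu$ be divisors on $S^2$ with fixed multiplicities, whose points converge as $\nu\to\infty$. For each limit point $q$, let $U_q$ be the tensor product of the $H_{m_i}$ with $p_i^\nu\to q$.*

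(i) *Every sequence of rational opers $L_\nu$ of type $D_\nu$ has a subsequence converging away from the limit points. The possible limits are exactly the rational opers which have at each $q$ a weight $\mu(q)$ with $V_{\mu(q)}\subset U_q$, and weight $0$ elsewhere.*

(ii) *A generic Lagrangian plane of such a limit defines a branched minimal sphere with $4+\sum_q|\mu(q)|$ embedded planar ends and with branching order $2\mu_2(q)$ at $q$. It is a limit of surfaces in the families $\mathcal F(L_\nu)$, locally uniformly away from its ends and the points $q$.*

*Proof of (i):* We may assume that no $q$ is $\infty$. The currents converge to those of the modules $U_q$ placed at the points $q$. Decompose each $U_q$ into irreducibles. The claim then follows from Theorem 8(iii) and the continuity of the joint spectrum.

*Proof of (ii):* A generic $\Lambda$ is transverse and has orders $\{e_1,e_2\}$ at each $q$. By (4.2), the spinors have a common zero of order $\mu_2(q)$ at $q$, and they satisfy (b) at all other points. They satisfy (a) by Lemma 3.

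The section $w$ has a divisor of degree $4$. It has a pole of order $|\mu(q)|$ at each $q$ and a simple zero at each end, which gives the number of ends.

Finally, identify solutions with their 3-jets at a regular point. The forms $\omega$ converge, so a basis of $\Lambda$ is a limit of bases of Lagrangian planes for $L_\nu$. By density, these planes may be taken transverse. The spinors then converge by (3.2). □

## 14 Surfaces with few ends

Table 1 gives the counts when all umbilics are simple, so that $V(D)$ is a tensor power of $\mathbb C^5$. They are computed from the rule that $V_\mu\otimes\mathbb C^5$ is the sum of the $V_{\mu'}$ with $\mu'$ a weight differing from $\mu$ by $\pm1$ in one entry, together with $V_\mu$ itself when $\mu_2>0$.

Table 1: Families with prescribed simple umbilics

| ends $n$ | 4 | 5 | 6 | 7 | 8 | 9 | 10 | 11 | 12 | 13 | 14 |
|---|---|---|---|---|---|---|---|---|---|---|---|
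| spheres, $c(D)$ | 1 | 0 | 1 | 0 | 3 | 1 | 15 | 15 | 105 | 190 | 945 |

| ends $n$ | 3 | 4 | 5 | 6 | 7 |
|---|---|---|---|---|---|
| projective planes, $r(D)$ | 1 | 0 | 6 | 4 | 55 |

All four-ended spheres come from $L=\partial^4$. After reparametrization, all six-ended spheres and all three-ended projective planes come from
$$L_{(1,0)}=\partial^4-4\,\partial z^{-2}\partial-8z^{-4},$$
whose solutions are spanned by $z^{-1},z,z^2,z^4$. Any five distinct points are the umbilics of exactly one family of nine-ended spheres.

With eight ends, the cross-ratio of the four umbilics is a free modulus. So unbranched null curves of degree 8 are not all equivalent, contrary to what is stated in [14, §4].

# Appendix

## A Tensor products of harmonic polynomials

**Lemma.** *Let $m_1\ge\dots\ge m_k\ge1$ have sum $N$.*

(i) *$c(D)>0$ if and only if either $N$ is even and $m_1\le N/2$, or $N$ is odd, $k\ge5$, and $m_1\le(N-3)/2$.*

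(ii) *$r(D)>0$ if and only if $N$ is odd or $k\ge3$.*

Let $C\subset\mathbb C^5$ be the null cone. Restriction identifies $V(D)$ with the polynomial functions on $C^k$ of multidegree $(m_1,\dots,m_k)$. Since $C^k$ is irreducible, a product of nonzero functions is nonzero.

*Proof of (i):* By the first fundamental theorem of invariant theory [8], the invariants are spanned by products of inner products $\langle x_i,x_l\rangle$ with $i\ne l$, and at most one determinant of five distinct $x_i$. Every such product is nonzero on $C^k$.

A product of inner products with prescribed degrees is a loopless multigraph with those degrees. Such a graph exists if and only if the sum of the degrees is even and at least twice the largest degree. This settles the case of even $N$.

For odd $N$ a determinant must occur. Hence $k\ge5$ and $m_1-1\le(N-5)/2$. Conversely, assume these inequalities and use $\det(x_1,\dots,x_5)$. The remaining degrees have the even sum $N-5$. Their maximum is $m_1-1$, unless $k\geq 6$ and $m_6=m_1$. In that exceptional case $N\ge\max(6m_1,7)$, so $N-5\ge2m_1$. In both cases the graph exists.

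*Proof of (ii):* Let $\xi_1,\xi_2,\xi_3$ be linear functions on $\mathbb C^5$ of weights $(1,0)$, $(0,1)$ and $(0,0)$. The product $\prod\xi_1(x_i)^{m_i}$ is a highest weight vector of weight $(N,0)$. If $k\ge3$, replace $\xi_1(x_1)\xi_1(x_2)\xi_1(x_3)$ in this product by the $3\times3$ determinant $\det(\xi_l(x_i))$. The result is a nonzero highest weight vector of weight $(N-2,1)$. One of these two weights has odd size.

If $k\le2$, the classical rule
$$H_m\otimes H_{m'}=\bigoplus_{i,l\geq0,\ i+l\le\min(m,m')}V_{(m+m'-2i-l,\ l)}$$
shows that every summand has size congruent to $N$ modulo 2. □

# References

[1] Beilinson, A., and Drinfeld, V. *Opers.* arXiv:math/0501398.

[2] Bryant, R. *A duality theorem for Willmore surfaces.* J. Diff. Geom. 20:23–53, 1984.

[3] Bryant, R. *Surfaces in conformal geometry.* Proc. Sympos. Pure Math. 48:227–240, 1988.

[4] Bryant, R. *Notes on projective, contact, and null curves.* arXiv:1905.06117.

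[5] Feigin, B., Frenkel, E., and Reshetikhin, N. *Gaudin model, Bethe ansatz and critical level.* Comm. Math. Phys. 166:27–62, 1994.

[6] Frenkel, E. *Gaudin model and opers.* Progr. Math. 237:1–58, 2005. arXiv:math/0407524.

[7] Frenkel, E. *Langlands correspondence for loop groups.* Cambridge: Cambridge University Press, 2007.

[8] Goodman, R., and Wallach, N. *Symmetry, representations, and invariants.* New York: Springer, 2009.

[9] Heller, S. *Willmore spheres in the 3-sphere revisited.* arXiv:2003.06922.

[10] Kusner, R. *Conformal geometry and complete minimal surfaces.* Bull. Amer. Math. Soc. 17:291–295, 1987.

[11] Kusner, R., and Schmitt, N. *The spinor representation of minimal surfaces.* arXiv:dg-ga/9512003.

[12] Lu, K. *Lower bounds for numbers of real self-dual spaces in problems of Schubert calculus.* SIGMA 14:046, 2018.

[13] Lu, K., Mukhin, E., and Varchenko, A. *Self-dual Grassmannian, Wronski map, and representations of $\mathfrak{gl}_N$, $\mathfrak{sp}_{2r}$, $\mathfrak{so}_{2r+1}$.* Pure Appl. Math. Q. 13:291–335, 2017.

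[14] Michelat, A. *On the moduli space of null curves in Klein's quadric.* arXiv:1905.04942.

[15] Mukhin, E., and Tarasov, V. *Lower bounds for numbers of real solutions in problems of Schubert calculus.* Acta Math. 217:177–193, 2016.

[16] Peng, C. K., and Xiao, L. *Willmore surfaces and minimal surfaces with flat ends.* Geometry and Topology of Submanifolds X, 259–265, 2000.

[17] Rybnikov, L. *A proof of the Gaudin Bethe Ansatz conjecture.* Int. Math. Res. Not. 2020(22):8766–8785. arXiv:1608.04625.
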